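\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\roman*)}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Mb}{\mathbb{M}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\zf}{\mathfrak{z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\es}{\mathsf{e}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\ani}{\mathrm{ani}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Lie}{Lie}
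\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\newtheorem{rmk}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}

\title{Coendoscopy and multiplicative mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that mirror symmetry for Hitchin systems respects products. For every complex semisimple group, the moduli stacks of stable parabolic Higgs bundles for the group and for its Langlands dual have isomorphic Chen--Ruan cohomology rings. This follows from an isomorphism of perverse graded algebras over the Hitchin base, which exchanges the coendoscopic and the endoscopic decomposition. Over the anisotropic locus the latter isomorphism also holds for Higgs bundles twisted by central gerbes.
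\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected projective curve of genus $g$ over $\C$, let $G$ be a connected semisimple group with maximal torus $T$, and let $\check G\supset\check T$ be the Langlands dual group. The orbifold cohomology of an anisotropic Hitchin fibre for $G$ decomposes in two ways. The twisted sectors are indexed by elements $s\in T$. Groechenig, Li, Wyss and Ziegler identify them with Hitchin fibres for coendoscopic groups, twisted by central gerbes \cite[Theorem 1.1]{GLWZ}. The isotypic components for the action of the Prym are indexed by elements $\kappa\in\check T$. By Ng\^o's geometric stabilisation they come from endoscopic groups \cite{Ng10}. Mirror symmetry should exchange $s$ and $\kappa$.

This exchange has been studied additively. For $\mathrm{SL}_n$ and $\mathrm{PGL}_n$ it is the conjecture of Hausel--Thaddeus \cite{HT03}, proved in \cite{GWZ20a} and again in \cite{MS21}; for its parabolic version see \cite{GO,Sh}. For general $G$ it is established on the level of point-counts of anisotropic fibres in \cite{GWZ20b,GLWZ}, and an additive conjecture over the whole base is formulated in \cite[Section 10.3]{BDINKP}.

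Orbifold cohomology is also a ring. Endoscopic classes multiply by the cup product, while coendoscopic sectors multiply by means of the obstruction bundle of Chen and Ruan. Point-counts see neither product. We prove that Langlands duality exchanges the two.

\begin{theorem}[Theorem \ref{global}]\label{A}
Let $S\subset X$ be a finite set with $|S|\geq2$ and $2g-2+|S|>0$. Let $M_0$ and $\check M_0$ be the moduli stacks of stable strongly parabolic Higgs bundles for $G$ and $\check G$, with full flags at $S$ and arbitrary generic weights on either side. There is an isomorphism of graded $\C$-algebras
\[
H^*_{\CR}(M_0,\C)\cong H^*_{\CR}(\check M_0,\C)
\]
which preserves the Hodge decomposition and the perverse filtration. For $g\geq2$ the same holds when $S$ is a single very general point.
\end{theorem}

The theorem comes from a statement about sheaves on the Hitchin base. Here is its form for the twisted stacks $\Mb_G^\beta$ of \cite{GLWZ}, with coefficients in a line bundle $D$ of even degree greater than $\max(2g-2,0)$. A central gerbe $\check\beta$ for $\check G$ defines a flat gerbe on $\Mb_G^\beta$. We write $K_G^{\beta,\check\beta}$ for the corresponding twisted Chen--Ruan complex on the anisotropic base $A^{\ani}$, and $\gr$ for the associated graded of the perverse filtration.

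\begin{theorem}[Corollary \ref{mult} and Theorem \ref{main}]\label{B}
The Chen--Ruan product respects the perverse filtration. There is an isomorphism
\[
\gr K_G^{\beta,\check\beta}\cong\gr K_{\check G}^{\check\beta,\beta}
\]
in the derived category of $A^{\ani}$ which is compatible with products and units. It maps the summand indexed by $(s,\kappa)$ to the summand indexed by $(\kappa,s)$.
\end{theorem}

The isomorphism is given by the explicit formula \eqref{Phi}. The summand $(1,1)$ yields a multiplicative form of the geometric non-standard fundamental lemma of \cite{Ng10}: the perverse graded stable cohomology rings of dual Hitchin fibres are isomorphic. As in \cite[Corollary 3.3]{GLWZ}, the twists play no role for this summand.

A support theorem determines a complex from its behaviour at a few generic points, but it says nothing about a morphism $K\otimes K\to K$. The main new idea is to regard the product as a morphism of modules over the homology of the Prym. In this category we prove a vanishing theorem, Proposition \ref{van}. It shows that the graded product is detected by the equivariant cohomology of the fibres with nodal cameral curve. In Section \ref{compare} we compute these rings. They are, up to torsion, subrings of a group algebra, cut out by a condition which is symmetric in $s$ and $\kappa$. In Section \ref{split} we use the symplectic form to pass from the graded ring to the ring itself.

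\begin{rmk}
Section \ref{prym} adapts the freeness and duality argument of Ng\^o's support theorem \cite[Section 7]{Ng10}. The use of Koszul duality and localisation goes back to \cite{GKM98,GKM04}. For compactified Jacobians, the multiplicativity of the perverse filtration is due to \cite{MSY}, and the independence of the graded ring of the degree to \cite{BMSY}; see \cite{Lar,Wen} for Pryms and $\mathrm{SL}_n$. These works rely on Fourier--Mukai transforms, which we do not use. The $\mathfrak{sl}_3$-action in Section \ref{split} was found by Schnell \cite{Sch}. We do not treat the singular moduli spaces of \cite{BDINKP}.
\end{rmk}

\section{The Chen--Ruan complex}

\subsection{Definitions}\label{defs}

Sheaves have complex coefficients and are taken in the analytic topology. Let $W$ be the Weyl group and $r$ the rank of $G$. We fix a point $\infty\in X$ and a $W$-equivariant isogeny $T\to\check T$. The latter identifies the Cartan algebras $\tf$, the quotients $\mathfrak c=\tf/W$ and the Hitchin bases $A=H^0(X,\mathfrak c_D)$ of the two groups. Objects attached to $\check G$ carry a check. We assume $\deg D>0$, put $\ell=\deg D-2g+2$, and consider a Hitchin map $\pi\colon M\to B$ of one of two kinds.

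\begin{itemize}
\item[(A)] The degree of $D$ is even and at least $2g$. We set $B=A^{\ani}$ and $M=\Mb_G^{\beta,\ani}$, where
$\beta\in H^2(X,Z(G))=X_*(T_{\ad})/X_*(T)$.
\item[(P)] We have $D=\omega_X(S)$ for a finite set $S\ni\infty$. Either $|S|\geq2$, or $\mathcal O(x-\infty)$ has infinite order for all $x\neq\infty$. We set $B=A\times_{\mathfrak c^S}\tf^S$. The stack $M$ parametrises stable Higgs bundles with Borel reductions at $S$ preserved by the residues. Stability refers to rational weights in the open alcove which are generic, meaning that no reduction to a maximal parabolic subgroup has parabolic degree zero.
\end{itemize}

The stacks are not rigidified, and all degrees in $\pi_1(G)$ are included. We use the following standard facts. For (A) see \cite[Sections 4 and 6]{Ng10} and \cite[Section 2.2]{GLWZ}, and for (P) see \cite{BKV,KSZ,Yun}. Projectivity is a theorem of Faltings \cite{Fa}, which in (P) is applied to equivariant Higgs bundles on a ramified cover of $X$ \cite{BS}.

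\begin{enumerate}
\item The Prym $\Pb\to B$, the stack of torsors under the regular centraliser $J$, is smooth of relative dimension $d$. With $b=\dim B$ we have $b=d+r\ell$ and $b+d=\dim G\cdot\deg D$.
\item The stack $M$ is a smooth separated Deligne--Mumford stack of pure dimension $b+d$, and its coarse space is projective over $B$. The deformation complex $\ad\theta\colon\ad E\to\ad E\otimes D$ of a point has cohomology only in degree one. In (P), $\ad E$ denotes the parabolic adjoint bundle.
\item The fibrewise neutral component $\Pb^0$ acts on $M$. Over the anisotropic locus all Higgs bundles are stable and all of $\Pb$ acts. The general fibre of $\pi$ is a $\Pb$-torsor.
\item In (P) the map $M\to\tf^S$ is smooth. Its fibre $M_0$ over $0$ carries a symplectic form $\sigma$ of weight one for the scaling action of $\Gm$, and the Hitchin functions Poisson commute.
\end{enumerate}

Let $IM$ be the inertia stack. The codimension of a component $N\subset IM$ is $\dim M-\dim N$.

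\begin{lemma}\label{age}
Every component $N$ of $IM$ has even codimension $2m_N$ and age $m_N$. The fibres of $N\to B$ have dimension at most $d-m_N$.
\end{lemma}

\begin{proof}
By Riemann--Roch, the $\zeta$-eigenspace of an automorphism on the tangent space of $M$ has dimension $\deg D\cdot\mathrm{rk}(\ad E)_\zeta$. This is symmetric under $\zeta\mapsto\zeta^{-1}$, so the age is half the codimension.

In (A) we may work \'etale locally on $B$ and take $\beta=0$; see Section \ref{untwist}. By \cite[Theorem 1.1 and Proposition 2.15]{GLWZ}, $N$ is then a twisted Hitchin stack for a coendoscopic group $H$. It has dimension $\dim H\cdot\deg D$, and its fibres have dimension $(\dim H\cdot\deg D-r\ell)/2$. This gives the claim.

In (P) the map $N\to\tf^S$ is smooth, and its fibre over $0$ is symplectic of dimension $2d-2m_N$. The form $\sigma$ is exact because it has weight one. So it vanishes on every proper subvariety, and the fibre of $N$ over $0\in B$ has dimension at most $d-m_N$. Since $\Gm$ contracts $B$ to $0$, the same bound holds for all fibres.
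\end{proof}

\begin{definition}
The \emph{Chen--Ruan complex} is $K=\bigoplus_N R\pi_*\C_N[-2m_N]$. Its product $K\otimes K\to K$ is given by the formula of \cite{CR,FG},
\[
x\cdot y=p_{3*}\big(p_1^*x\cup p_2^*y\cup c_{\mathrm{top}}(\mathrm{Ob})\big).
\]
Here $I^2M$ is the stack of points with two automorphisms $s,t$, the maps $p_1,p_2,p_3\colon I^2M\to IM$ remember $s$, $t$ and $st$, and $\mathrm{Ob}$ is the obstruction bundle.
\end{definition}

The three maps are $\Pb^0$-equivariant. So is $\mathrm{Ob}$, since it is built functorially from the normal bundle of $I^2M\to M$ and the action of $s$ and $t$ on it. Hence $K$ and its product are defined in the $\Pb^0$-equivariant derived category of $B$.

\begin{construction}
In (A), let $\check\beta\in X^*(T_{\mathrm{sc}})/X^*(T)$. This is both a central gerbe for $\check G$ and a character of $\pi_1(G)$. Trivialise $\beta$ at the point $\infty$, and let $\widehat M\to M$ be the $\pi_1(G)$-gerbe of lifts of $E_\infty$ to $G_{\mathrm{sc}}$. It is acted on by a finite gerbe over $\Pb^0$, which has the same equivariant derived category as $\Pb^0$. The sectors of the elements of $\pi_1(G)$ give a central copy of the group algebra $\C[\pi_1(G)]$ in the Chen--Ruan complex of $\widehat M$. We let $K^{\beta,\check\beta}$ be the direct factor on which it acts through $\check\beta$.
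\end{construction}

From now on, in (A) we write $K=K_G^{\beta,\check\beta}$ and $\check K=K_{\check G}^{\check\beta,\beta}$. In (P) there are no twists.

\subsection{Relation to the untwisted case}\label{untwist}

Let $\widetilde A$ be the space of $a\in A^{\ani}$ with $a(\infty)$ regular semisimple, together with a point of the cameral curve above $\infty$. It is a $W$-torsor over an open subset of $A^{\ani}$. Over $\widetilde A$ the centraliser of the Higgs field is identified with $T$ near $\infty$.

An automorphism is determined by its value $s\in T$ at $\infty$. So over $\widetilde A$ the inertia stack is a disjoint union of closed substacks $M^s$. Moreover every $\lambda\in X_*(T)$ defines a section $h_\lambda$ of $\Pb$, the Hecke modification at $\infty$. For $\xi=(s,\kappa)\in T\times\check T$ we let $K_\xi$ be the summand of the untwisted complex $K^{0,0}$ which belongs to $M^s$ and to the generalised eigenvalue $\kappa(\lambda)$ of $h_\lambda^*$. On stalks, $h_\lambda^*$ acts through the finite group $\pi_0(\Pb_a)$.

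The union of the stacks $\Mb_G^\beta$ over all $\beta$ is the stack of $G_{\ad}$-Higgs bundles with a lift to $G$ over $X\setminus\infty$. Hence $h_\lambda$ is defined for every $\lambda\in X_*(T_{\ad})$. It is a $\Pb$-equivariant isomorphism $\Mb_G^\beta\to\Mb_G^{\beta+\lambda}$ over $\widetilde A$.

\begin{construction}\label{psi}
Choose lifts $\lambda\in X_*(T_{\ad})$ of $\beta$ and $\mu\in X^*(T_{\mathrm{sc}})$ of $\check\beta$. The sectors of $\widehat M$ over $\widetilde A$ are indexed by elements $\hat s\in T_{\mathrm{sc}}$, and each is a gerbe over the sector $M^s$ of the image $s\in T$. Multiply by $\mu(\hat s)$ on this sector and apply $h_\lambda^*$. This gives an equivariant multiplicative isomorphism
\[
\psi_{\lambda,\mu}\colon K^{\beta,\check\beta}|_{\widetilde A}\to K^{0,0}|_{\widetilde A}.
\]
Adding $(\lambda',\mu')\in X_*(T)\times X^*(T)$ to $(\lambda,\mu)$ multiplies it by $\kappa(\lambda')\mu'(s)$ on the stalks of $K_{(s,\kappa)}$.
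\end{construction}

We also fix, for each of the two groups, a section of the regular locus of the untwisted stack over $\widetilde A$, and call it the \emph{base section}. In (A) we take a Kostant section, which is pulled back from $A$. In (P) the degree of $D$ may be odd. The Kostant section of $G_{\ad}$ has constant underlying bundle, so it lifts to some $\Mb_G^{\beta_0}$, and we translate it by a suitable $h_\lambda$.

\subsection{Nodal cameral curves}

For $a\in B$, let $d-\delta(a)$ be the dimension of the maximal abelian quotient of $\Pb_a^0$.

\begin{definition}
A point $a\in B$ is \emph{nodal} if the following hold.
\begin{enumerate}
\item It is anisotropic, and its discriminant does not vanish at $\infty$, nor on $S$ in case (P).
\item At each zero of the discriminant exactly one pair of roots vanishes, and the zero is simple (a \emph{branch point}) or double (a \emph{node}).
\end{enumerate}
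\end{definition}

The nodal locus $B^\natural$ is open, and on it $\delta(a)$ is the number of nodes \cite[Section 4.9]{Ng10}. In (P), the stack $M|_{B^\natural}$ is the pullback of the non-parabolic stack along the \'etale map $B^\natural\to\widetilde A$.

\begin{proposition}\label{delta}
Let $Z\subset B$ be an irreducible subvariety and $a\in Z$ a general point. Then $\codim Z\geq\delta(a)$. If equality holds, then $a$ is nodal.
\end{proposition}

We call $Z$ \emph{critical} if equality holds. The inequality is the $\delta$-regularity studied in \cite{Ng10,dCFFM}. We need the case of equality, so we give a proof, which follows the classical argument for Severi varieties.

\begin{proof}
Since $B\to A$ is quasi-finite, we may assume $Z\subset A$. Let $\nu\colon Y\to X$ be the normalisation of an irreducible component of the reduced cameral curve of $a$, and let $\phi\in H^0(Y,\tf\otimes D)$ be the tautological section. Let $\zf\subset\tf$ be the intersection of the root hyperplanes containing the image of $\phi$. The cover $\nu$ is Galois, its group $W_0$ acts on $\zf$, and $\phi$ is invariant. Since $\zf$ is self-dual, we have dual vector bundles
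\[
\Ec=(\nu_*\mathcal O_Y\otimes\zf)^{W_0},\qquad\Ec^\vee=(\nu_*\omega_{Y/X}\otimes\zf)^{W_0}.
\]

The canonical homomorphism $J\to T$ over $\tf$ \cite[Section 2.4]{Ng10} gives a homomorphism from $\Pb_a^0$ to the abelian variety $\mathrm{Pic}^0(Y)\otimes X_*(T)$. Its derivative is induced by a map $\Lie J_a\to\Ec$. This map is generically surjective, because the generic fibre of $J_a$ contains a torus with Lie algebra $\zf$. It is therefore surjective on $H^1$, and $h^1(\Ec)\leq d-\delta(a)$.

Replace $Z$ by an \'etale open. We may then assume that $Z$ is smooth, that the pairs $(Y,\phi)$ form a smooth family with constant ramification, and that the zeros of the non-zero sections $\alpha(\phi)$ move without colliding. Differentiate $\phi$ along a tangent vector of $Z$, keeping the point of $X$ fixed. Near a point of ramification index $e$ lying over $x(z)$, $z\in Z$, use the coordinates $t=x-x(z)$ and $y=t^{1/e}$. Then $\phi$ is a power series in $y$, and the derivative is
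\begin{equation}\label{dot}
\dot\phi=\partial_z\phi-\dot x\,\partial_t\phi .
\end{equation}
It has a pole of order at most $e-1$ in $y$. As $\phi$ determines $a$, we obtain an injection $T_aZ\to H^0(\Ec^\vee\otimes D)$. Now $H^0(\Ec\otimes\omega_XD^{-1})=0$ since $\ell>0$. So Serre duality and Riemann--Roch give
\[
\dim Z\leq h^0(\Ec^\vee\otimes D)=h^1(\Ec)-\dim\zf^{W_0}+\ell\dim\zf .
\]
Using $b=d+r\ell$ we find
\[
\codim Z-\delta(a)\geq\ell(r-\dim\zf)+\dim\zf^{W_0}\geq0 .
\]

Suppose that $Z$ is critical. Then $\zf=\tf$ and $\tf^{W_0}=0$, so $a$ is anisotropic. Moreover $T_aZ=H^0(\Ec^\vee\otimes D)$. For every $x\in X$, the line bundle $\omega_XD^{-1}(x)$ has negative degree, or has degree zero and infinite order, or is trivial. In each case $H^0(Y,\tf\otimes\omega_XD^{-1}(x))^{W_0}=0$. Hence $\Ec^\vee\otimes D$ is globally generated.

Let $x$ be a zero of the discriminant, and choose a point of $Y$ above it. Let $\tf'\neq0$ be the quotient of $\tf$ by the common kernel of the roots vanishing there. The fibre of $\Ec^\vee\otimes D$ at $x$ surjects onto
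\[
\big(y^{1-e}\C[[y]]/y\C[[y]]\otimes\tf'\big)^{\mu_e},
\]
a space of dimension $\dim\tf'$. The first term of \eqref{dot} maps to zero in it, because the image of $\phi$ in $\tf'$ vanishes at $y=0$ for all $z$. So this space is spanned by the vectors $\dot x\,\partial_t\phi$. It follows that $\dim\tf'=1$, and that the corresponding root vanishes to order at most one in $t$. It also follows that $x$ moves with $a$, so it is neither $\infty$ nor a point of $S$.
\end{proof}

\section{Rigidity of the product}

\subsection{The action of the Prym}\label{prym}

Let $p\colon\Pb^0\to B$ be the projection and $\Hb=p_!p^!\C$ its relative homology. This is a cocommutative Hopf algebra in the derived $\infty$-category of $B$. By the Barr--Beck theorem, $\Pb^0$-equivariant complexes on $B$ are the same as $\Hb$-modules, compatibly with tensor products.

Put $\Tb=\mathcal H^{-1}(\Hb)$, so that $\Tb_a=H_1(\Pb_a^0,\C)$. The abelian quotient of $\Pb_a^0$ gives a quotient $\Tb_a^{\ab}$ of dimension $2(d-\delta(a))$. The kernel $\Tb_a^{\aff}$ has dimension at most $\delta(a)$, with equality if $a$ is nodal.

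An integral class $v\in\Tb_a$ is a vector in $\Lie\Pb_a$ with $\exp v=1$. Since $\exp$ is \'etale, $v$ extends to a holomorphic section with $\exp v=1$ over a small ball $U\ni a$. Thus $v$ defines a circle action on $M|_U$, and the maps $\Tb_a\to\Tb_{a'}$ for $a'\in U$ are injective.

The group scheme $J$ is open in the $W$-invariants of the Weil restriction of $T$ along $\tf\to\mathfrak c$. So a multiple of our isogeny induces a homomorphism $J\to\check J$, which has an inverse up to multiplication by an integer; compare \cite[Section 4.18]{Ng10}. We use it to identify $\Tb$ with $\check\Tb$. In particular the two groups have the same function $\delta$ and the same critical subvarieties.

\begin{construction}
Filter $\Hb$ by the standard truncations and $K$ by $P_iK={}^p\tau_{\leq i+b}K$. Tensoring with a constructible sheaf is right exact for the perverse t-structure, so $K$ is a filtered $\Hb$-module. Hence
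\[
Q=\gr K=\bigoplus_iQ_i\qquad\text{is a graded module over}\qquad\Lambda=\gr\Hb=\bigoplus_j\textstyle\bigwedge^j\Tb[j],
\]
where $\Tb[1]$ has perversity $-1$. We write $\iota_v$ for the action of a local section $v$ of $\Tb$.

The \emph{level} of a class of cohomological degree $n$ and perversity $i$ is $n-2i$. Levels add under tensor products, and $\iota_v$ raises the level by one.
\end{construction}

The part of perversity $i$ of $\Lambda^{\otimes n}\otimes Q$ lies in ${}^pD^{\leq i+b}$, so it has no negative Ext groups with $\check Q_i$. The bar resolution then shows that a morphism of $\Lambda$-modules $Q\to\check Q$ is just a morphism of graded perverse sheaves which commutes with all $\iota_v$.

Fix an algebraic Whitney stratification of $B$ with connected strata, adapted to $\Tb$, $Q$, $\check Q$ and $\delta$. For a stratum $i_Z\colon Z\to B$ and $a\in Z$ put $Q_a^!=(i_Z^!Q)_a$. Choose a complement $V$ of $\Tb_a^{\aff}$ in $\Tb_a$. The \emph{socle} of a $\bigwedge V$-module is the common kernel of the $\iota_v$, $v\in V$.

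\begin{lemma}\label{free}
The cohomology groups of $Q_a$ and $Q_a^!$ are free over $\bigwedge V$. The former has level $\leq0$. The socle of the latter has level $\geq2(\codim Z-\delta(a))$.
\end{lemma}

\begin{proof}
The assertions pass to direct summands, so we may argue with the full complex of $M$ or $\widehat M$. By Lemma \ref{age}, $K[b+d]$ is a sum of complexes $R\pi_*\C_N[\dim N]$, and $K\in D^{\leq2d}$. The decomposition theorem, relative hard Lefschetz and Verdier duality give
\[
K\cong\bigoplus Q_i,\qquad Q_i\cong Q_{2d-i}[2d-2i],\qquad\mathbb DQ_i\cong Q_{2d-i}[2b+2d].
\]
The first two show that $Q_i\in D^{\leq2i}$, which is the bound for $Q_a$. The third then shows that $Q_a^!$ has level $\geq2\codim Z-2d$. The socle of a free module is the image of a product of $\dim V=2(d-\delta(a))$ operators $\iota_v$. So it remains to prove freeness.

The stabiliser in $\Pb_a^0$ of a point $m\in M_a$ is affine. Otherwise it would contain a non-trivial anti-affine subgroup. Such a group acts trivially on $T_mM_a$ and contains a circle. The extension of this circle to $U$ then acts trivially on $T_mM$, hence trivially near $m$. This is impossible, since $\pi$ is open and its general fibre is a torsor.

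Let $\eta$ be a relatively ample class. The operators $\iota_v$ come from circle actions, so they are derivations for the cup product. If $\eta_v$ denotes cup product with the class $\iota_v\eta$ of degree one, then on $K|_U$
\begin{equation}\label{cliff}
\iota_w\eta_v+\eta_v\iota_w=\iota_w\iota_v\eta .
\end{equation}
The right-hand side is constant on each connected component of $IM_a$, and can be computed on a closed orbit. As stabilisers are affine, a closed orbit is isogenous to the abelian quotient of $\Pb_a^0$. So \eqref{cliff} is a bilinear form on $\Tb_a$ with radical $\Tb_a^{\aff}$. Thus the operators $\iota_v,\eta_v$ for $v\in V$ generate a non-degenerate Clifford algebra on each component. It acts on the perverse cohomology sheaves, and all its modules are free over $\bigwedge V$.
\end{proof}

Write $Q=\bigoplus_ZQ_Z$ for the decomposition by strict supports.

\begin{corollary}\label{supp}
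Every support $Z$ is critical. On a dense open subset of $Z$ there is a canonical isomorphism of $\Lambda$-modules
\[
Q_Z\cong\Lc_Z\otimes\textstyle\bigwedge^\bullet(\Tb^{\ab})^\vee,
\]
where $\Lc_Z$ is a local system placed in perversity $\codim Z$ and degree $2\codim Z$.
\end{corollary}

\begin{proof}
The operators $\iota_v$ and $\eta_v$ are local morphisms of perverse sheaves, so they preserve $Q_Z$. At a general point $a\in Z$, the stalk of $Q_Z$ is a summand of both $Q_a$ and $Q_a^!$. So its socle $\Lc_{Z,a}$ has level $\leq0$ and $\geq2(\codim Z-\delta(a))$. By Proposition \ref{delta}, $Z$ is critical and the level is zero. A class of perversity $i$ in this stalk has degree $i+\codim Z$, so the socle has perversity $\codim Z$.

For $w\in\Tb_a^{\aff}$, the operator $\iota_w$ preserves the socle and raises the level, so it kills the socle. It anticommutes with the $\eta_v$, so it kills the whole stalk. Thus the stalk is a free module over $\bigwedge\Tb_a^{\ab}$ whose socle is its part of lowest perversity. Projection to that part identifies it with $\Hom(\bigwedge\Tb_a^{\ab},\Lc_{Z,a})$.
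\end{proof}

\subsection{A vanishing theorem}

In the complexes $\RHom$ below, a map of degree $n$ which raises the perversity by $k$ has level $n-2k$. They are computed by the normalised bar resolution, of which only finitely many terms contribute in each degree.

\begin{proposition}\label{van}
Let $N$ be a bounded constructible graded $\Lambda$-module, adapted to the stratification, whose stalks have level $\leq0$. Then $i_Z^!R\mathcal Hom_\Lambda(N,Q)$ is locally constant with stalk $\RHom_{\Lambda_a}(N_a,Q_a^!)$, and it has level $\geq2(\codim Z-\delta(a))$. In particular $R\mathcal Hom_\Lambda(N,Q)$ has level $\geq0$.
\end{proposition}

\begin{proof}
The description of the stalk follows from $i^!R\mathcal Hom(-,-)=R\mathcal Hom(i^*-,i^!-)$, applied to the bar resolution. Write $\Lambda_a=\bigwedge\Tb_a^{\aff}\otimes\bigwedge V$. Then
\[
\RHom_{\Lambda_a}(N_a,Q_a^!)=\RHom_{\bigwedge\Tb_a^{\aff}}(\C,N'),\qquad N'=\RHom_{\bigwedge V}(N_a,Q_a^!).
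\]
Free modules over an exterior algebra are cofree. So by Lemma \ref{free}, the cohomology of $N'$ consists of the linear maps from $H^*(N_a)$ to the socle of $H^*(Q_a^!)$. It has level $\geq2(\codim Z-\delta(a))$. Filtering $N'$ by perversity gives a spectral sequence
\begin{equation}\label{ss}
H^*(N')\otimes\Sym(\Tb_a^{\aff})^\vee\Longrightarrow H^*\RHom_{\Lambda_a}(N_a,Q_a^!).
\end{equation}
The polynomial generators have degree two and perversity one, hence level zero. This proves the bound. The last assertion follows from Proposition \ref{delta} by induction over the strata.
\end{proof}

\begin{corollary}\label{mult}
The product $K\otimes K\to K$ lifts uniquely to a morphism of filtered $\Hb$-modules. It therefore induces a morphism of graded $\Lambda$-modules $Q\otimes Q\to Q$.
\end{corollary}

\begin{proof}
The complex $C=\RHom_\Hb(K\otimes K,K)$ is filtered, and $\gr_kC$ is the part of $\RHom_\Lambda(Q\otimes Q,Q)$ of perversity $k$. By Proposition \ref{van} this part lies in degrees $\geq2k$. Hence $H^0(P_0C)\to H^0(C)$ is bijective.
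\end{proof}

\subsection{A criterion for multiplicativity}

Let $a$ be a general point of a critical stratum $Z$, and put $\delta=\delta(a)$ and $\Ss=\Sym\Tb_a^\vee$. By Koszul duality, $\Kc=\RHom_{\Lambda_a}(\C,-)$ is a monoidal equivalence from finite-dimensional graded complexes of $\Lambda_a$-modules to perfect graded complexes of $\Ss$-modules. We use the level as the cohomological degree on the target, so that $\Ss$ is an ordinary graded ring.

Call a finitely generated graded $\Ss$-module \emph{negligible} if its support has dimension less than $\delta$. This depends only on its Hilbert function. A bar denotes the quotient by the largest negligible submodule. We consider two $\Ss$-algebras:
\[
R_a=\text{the cohomology of level zero of }\Kc(Q_a),\qquad H_a=H^*\RHom_{\Hb_a}(\C,K_a).
\]
The second is the $\Pb_a^0$-equivariant Chen--Ruan cohomology of the fibre.

\begin{proposition}\label{crit}
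\begin{enumerate}
\item There is a natural injective homomorphism of $\Ss$-algebras $\overline R_a\to\overline H_a$.
\item Let $\Phi\colon Q\to\check Q$ be a morphism of $\Lambda$-modules. Suppose that $\overline R_a\to\overline{\check R}_a$ is multiplicative at a general point of each critical stratum. Then $\Phi$ is multiplicative.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that the cone of $\Kc(Q_a^!)\to\Kc(Q_a)$ has negligible cohomology. The cone of $Q_a^!\to Q_a$ is $R\Gamma(U\setminus Z,Q)$. By triangulating the link of $Z$, we see that it is a finite iterated extension of shifted $\Lambda_a$-modules $Q_{a'}$ with $a'\in U\setminus Z$. The locus where all nodes persist has codimension $\delta$, so it equals $Z$ near $a$. Thus $\delta(a')<\delta$. By Lemma \ref{free}, $Q_{a'}$ is free over a complement of $\Tb_a\cap\Tb_{a'}^{\aff}$ in $\Tb_a$. As in \eqref{ss}, the cohomology of $\Kc(Q_{a'})$ is then a subquotient of a finite free module over a polynomial ring in at most $\delta(a')$ variables. So it is negligible.

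Now $\Kc(Q_a)$ has level $\leq0$ and $\Kc(Q_a^!)$ has level $\geq0$. Let $R_a^!$ be the cohomology of level zero of the latter. We obtain:
\begin{itemize}
\item[(a)] the cohomology of $\Kc(Q_a)$ of negative level is negligible;
\item[(b)] the map $R_a^!\to\overline R_a$ is injective.
\end{itemize}
For (b), the kernel is negligible. On the other hand, no differential of \eqref{ss} for $N_a=\C$ ends in level zero. So $R_a^!$ is an iterated extension of submodules of free modules over a polynomial ring in $\delta$ variables, and it has no non-zero negligible submodule.

(i) The complex $C=\RHom_{\Hb_a}(\C,K_a)$ is filtered, with $\gr C=\Kc(Q_a)$. Since $\gr_iC$ lies in degrees $\leq2i$, we have $R_a=\bigoplus_iH^{2i}(P_iC)$. This maps to $H_a$, multiplicatively by Corollary \ref{mult}. The kernel consists of the images of the differentials in the spectral sequence of $C$. These start in finitely many negative levels, so the kernel is negligible by (a).

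(ii) Let $\Delta\colon Q\otimes Q\to\check Q$ be the difference of the two products. By Proposition \ref{van}, morphisms of $\Lambda$-modules $Q\otimes Q\to\check Q$ are the global sections of a constructible sheaf. Suppose $\Delta\neq0$, and let $Z$ be a stratum which is open in its support. Then for $a\in Z$ it gives a non-zero morphism $\Delta^!\colon Q_a\otimes Q_a\to\check Q_a^!$. By Proposition \ref{van}, $Z$ is critical.

The source of $\Kc(\Delta^!)$ has level $\leq0$ and its target has level $\geq0$. So $\Delta^!$ is determined by the induced map $R_a\otimes_\Ss R_a\to\check R_a^!$. By hypothesis, its composition with $\check R_a^!\to\overline{\check R}_a$ is zero. By (b) we get $\Delta^!=0$, a contradiction.
\end{proof}

\section{Comparing dual groups}\label{compare}

\subsection{Equivariant cohomology of nodal fibres}

In this subsection we work with the untwisted stack over $\widetilde A$. Let $a\in\widetilde A$ be any nodal point, with nodes $x_1,\dots,x_\delta$. Let $Y$ be the component of the normalised cameral curve through the marked point, and $W_a\subset W$ its stabiliser. Put
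\[
\Gamma=\{s\in T^{W_a}:\alpha(s)=1\text{ for every root $\alpha$ vanishing at a ramification point of }Y\},
\]
and define $\check\Gamma\subset\check T$ in the same way with coroots. The sections $h_\lambda$ give a surjection $X_*(T)\to\pi_0(\Pb_a)$, and the characters of $\pi_0(\Pb_a)$ form the group $\check\Gamma$ \cite[Section 4.10]{Ng10}.

An \emph{orientation} of the node $x_j$ is a choice of a root $\alpha_j$ vanishing at a point of $Y$ above $x_j$, up to the action of $W_a$ on such pairs. Its coroot orients the node for $\check G$. Fix orientations. For $\xi=(s,\kappa)\in\Gamma\times\check\Gamma$ put
\[
I(s)=\{j:\alpha_j(s)\neq1\},\qquad I(\kappa)=\{j:\kappa(\alpha_j^\vee)\neq1\},\qquad I(\xi)=I(s)\cup I(\kappa).
\]

We recall the geometry of $M_a$. Away from the nodes every Higgs field is regular. The affine Springer fibre at $x_j$ is that of a Levi subgroup of semisimple rank one, and is a union of infinite chains of projective lines \cite{GKM04}. Its vertices are the points where $\theta(x_j)$ is semisimple. They form an $X_*(T)$-torsor, and two vertices are joined by an edge if they differ by $\alpha_j^\vee$. The reduced local Prym is $X_*(T)\times T/\ker\alpha_j$, and $T/\ker\alpha_j=\Gm$ acts simply transitively on each open edge.

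The product formula \cite[Proposition 4.15.1]{Ng10} therefore gives, up to homeomorphism,
\begin{equation}\label{prod}
[M_a/\Pb_a]=\prod_{j=1}^\delta[C_j/\Gm],
\end{equation}
where $C_j$ is a rational curve with one node. The $\pi_0(\Pb_a)$-cover $[M_a/\Pb_a^0]$ has monodromy $\pm\alpha_j^\vee$ along the loop of $C_j$.

Away from the discriminant, an automorphism of finite order is an element $s\in T^{W_a}$. It extends over the branch points if and only if $s\in\Gamma$ \cite[Section 2.4]{Ng10}. It extends over $x_j$ if and only if it fixes the given point of the chain. So for $s\in\Gamma$, the fibre $M_a^s$ is obtained from \eqref{prod} by replacing $C_j$ by its node for $j\in I(s)$. All other sectors are empty.

Let $F\subset M_a$ be the closed orbit, which lies over the product of the nodes. It is contained in every $M_a^s$. The set $\pi_0(F)$ is a $\pi_0(\Pb_a)$-torsor, and $[F/\Pb_a^0]=\pi_0(F)\times B\Gm^\delta$. The torus $\Gm^\delta$ is isogenous to the affine part of $\Pb_a^0$.

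At a point of $F$, the group $\Gamma$ acts trivially on the kernel of $\ad\theta$ and on its cokernel modulo torsion. The torsion consists of the root lines of $\pm\alpha_j$ at the points $x_j$. Hence, up to terms on which $\Gamma$ acts trivially,
\begin{equation}\label{tangent}
TM|_F=\sum_j(L_j+L_j^{-1}),
\end{equation}
where $\Gamma$ acts on $L_j$ through $\alpha_j$. The lines $L_j^{\pm1}$ are tangent to the two edges through the vertex. So the classes $u_j=c_1(L_j)$ are, up to sign, the standard generators of $H^*(B\Gm^\delta)$, and $\Ss$ surjects onto $\C[u]=\C[u_1,\dots,u_\delta]$.

\begin{construction}
At each node the base section lies on an open edge. Let $o_j$ be the end of this edge for which the other end is $o_j-\alpha_j^\vee$. Moving to $o_j$ at every node gives a point $o\in F$. For $\kappa\in\check\Gamma$, define $\chi_\kappa\in H^0(F)$ by $\chi_\kappa(h_\lambda o)=\kappa(\lambda)$.

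Write $\langle e^{2\pi i\vartheta}\rangle=\vartheta$ for $0\leq\vartheta<1$. For $s\in\Gamma$, let $1_s$ be the unit of the copy of $F$ in the sector $s$, and put
\[
\varepsilon_s=1_s\prod_{j\in I(s)}u_j^{-1}\exp\big(\pi i\langle\alpha_j(s)^{-1}\rangle\big).
\]
\end{construction}

The $\varepsilon_s\chi_\kappa$ form a basis of $\bigoplus_sH^*_{\Pb_a^0}(F)[u^{-1}]\,1_s$ over $\C[u^{\pm1}]$. We use this basis to identify that module with the group algebra $\C[u^{\pm1}][\Gamma\times\check\Gamma]$. Write $u^I=\prod_{j\in I}u_j$.

\begin{proposition}\label{nodal}
\begin{enumerate}
\item Restriction to $F$ induces an isomorphism of rings
\[
\overline H_a\cong\bigoplus_{\xi=(s,\kappa)}u^{I(\xi)}\,\C[u]\,\varepsilon_s\chi_\kappa\ \subset\ \C[u^{\pm1}][\Gamma\times\check\Gamma].
\]
\item The lowest non-zero cohomology group of $K_{\xi,a}$, equivariant or not, is a line in degree $2|I(\xi)|$. It is spanned by a unique class $\gamma_\xi$ which restricts to $u^{I(\xi)}\varepsilon_s\chi_\kappa$.
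\item Reversing the orientation of $x_j$ multiplies $\gamma_\xi$ by $-\alpha_j(s)\kappa(\alpha_j^\vee)$ if $j\in I(\xi)$, and fixes it otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
The $\Gm$-equivariant cohomology of $C_j$ with monodromy $\zeta$ is computed on the normalisation, by the complex
\[
\{(f_0,f_\infty)\in\C[u_j]^2:f_0(0)=f_\infty(0)\}\to\C[u_j],\qquad(f_0,f_\infty)\mapsto f_\infty-\zeta f_0 .
\]
For $\zeta\neq1$, restriction to the node identifies it with $u_j\C[u_j]$. For $\zeta=1$ it is $\C[u_j]$, together with one torsion class in degree one. Applying the K\"unneth formula to \eqref{prod} gives (i) as a statement about modules, and the equivariant form of (ii). Equivariant and ordinary cohomology agree in their lowest non-zero degree, so (ii) follows.

We compute the product as in \cite{CH}. The map $p_3\colon M^s\cap M^t\to M^{st}$ is a closed embedding whose image contains $F$. So after restriction to $F$, the Gysin map is multiplication by the Euler class of the normal bundle. Consider a line in $TM|_F$ on which $s,t$ act by $\zeta,\zeta'$. It occurs in the sum of this normal bundle and $\mathrm{Ob}$ with multiplicity $n(\zeta,\zeta')=\langle\zeta\rangle+\langle\zeta'\rangle-\langle\zeta\zeta'\rangle$. By \eqref{tangent}, restriction is a ring homomorphism for the product
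\[
1_s\cdot1_t=1_{st}\prod_ju_j^{\,n(\alpha_j(s),\alpha_j(t))}\,(-u_j)^{\,n(\alpha_j(s)^{-1},\alpha_j(t)^{-1})}.
\]
Since $\langle\zeta\rangle+\langle\zeta^{-1}\rangle=1$ for $\zeta\neq1$, this says exactly that $\varepsilon_s\varepsilon_t=\varepsilon_{st}$. Clearly $\chi_\kappa\chi_{\kappa'}=\chi_{\kappa\kappa'}$. This proves (i).

Reversing the orientation replaces $u_j$ by $-u_j$ and $o_j$ by $o_j-\alpha_j^\vee$. So $\chi_\kappa$ is multiplied by $\kappa(\alpha_j^\vee)$. If $\vartheta=\langle\alpha_j(s)\rangle\neq0$, then $\varepsilon_s$ is multiplied by $-e^{\pi i\vartheta}e^{-\pi i(1-\vartheta)}=\alpha_j(s)$. This proves (iii).
\end{proof}

\begin{lemma}\label{flat}
Let $I=I(\xi)$, and let $Z_I\subset U$ be the locus where the nodes $x_j$, $j\in I$, persist.
\begin{enumerate}
\item The complex $K_\xi|_U$ is supported on $Z_I$. For $a'\in Z_I$, the germ $\gamma_\xi(a)$ restricts to $\gamma_\xi(a')$.
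\item The class $\gamma_\xi$ has perversity $|I|$, and it lies in a summand of $Q$ whose support has codimension $|I|$.
\item If $a$ is a general point of a critical subvariety $Z$, then $\overline R_a=\overline H_a$. Moreover the $\gamma_\xi$ with $I(\xi)=\{1,\dots,\delta\}$ form a basis of $\Lc_{Z,a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If the node $x_j$ does not persist, it splits into two branch points with root $\alpha_j$. Hence $\xi$ belongs to the group $\Gamma\times\check\Gamma$ of $a'$ exactly when $a'\in Z_I$.

Over $Z_I$ the torus $\Gm^I$ acts on $M^s$ by Hecke modifications. Moving the base section to $o_j$ for $j\in I$ only gives a fixed section $o_I\colon Z_I\to M^s$. A class of lowest degree has a unique $\Gm^I$-equivariant lift, which we pull back along $o_I$. The point $o_I(a')$ is connected to $o(a')$ inside the fixed locus of $\Gm^I$. So the pullback of $\gamma_\xi(a')$ to $H^*(B\Gm^I)$ is
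\[
u^{I\setminus I(s)}\prod_{j\in I(s)}\exp\big(\pi i\langle\alpha_j(s)^{-1}\rangle\big).
\]
This class is non-zero and independent of $a'$. The pullback of the germ $\gamma_\xi(a)$ is locally constant on $Z_I$. So the germ and $\gamma_\xi(a')$ have the same non-zero pullback. They lie on one line by Proposition \ref{nodal}(ii), hence they are equal.

(ii) The locus $Z_I$ is cut out by $|I|$ equations. By Proposition \ref{delta} it has codimension $|I|$, and a general point $a'$ of it has exactly $|I|$ nodes. Near $a'$ the complex $Q_\xi$ has strict support $Z_I$, so the claim holds at $a'$ by Corollary \ref{supp}. At $a$, the line spanned by $\gamma_\xi$ is the whole cohomology of $Q_{\xi,a}$ in its degree. So it lies in a single summand of the decomposition by perversity and support, and (i) identifies that summand.

(iii) By (ii), $\gamma_\xi$ has level zero. Being of lowest degree, it lifts uniquely to $R_a$. These classes generate $\overline H_a$ over $\Ss$, so the injection of Proposition \ref{crit}(i) is bijective.

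If $I(\xi)$ contains all nodes, then $Q_\xi$ is supported on $Z$ near $a$, and $\gamma_\xi$ spans its socle. Otherwise $\gamma_\xi$ lies in a summand with larger support, and it generates the $\xi$-part of $\overline R_a$. By Corollary \ref{supp}, $Q_Z$ contributes the direct summand $\Lc_{Z,a}\otimes\C[u]$ to $\overline R_a$. So the $\xi$-part of $\Lc_{Z,a}$ is zero.
\end{proof}

\subsection{The mirror isomorphism}

\begin{theorem}\label{main}
In both situations \textup{(A)} and \textup{(P)} there is an isomorphism of graded $\Lambda$-modules $\Phi\colon Q\to\check Q$ on $B$ which is compatible with products and units. Over $\widetilde A$ it maps $Q_{(s,\kappa)}$ to $\check Q_{(\kappa,s)}$.
\end{theorem}

\begin{proof}
Passing to the dual group exchanges $\Gamma$ and $\check\Gamma$, and preserves the sets $I(\xi)$. The isogeny $T\to\check T$ is $W$-equivariant, so it pulls $\alpha_j^\vee$ back to a multiple of $\alpha_j$. Hence the identification $\Tb^{\aff}_a=\check\Tb^{\aff}_a$ gives $u_j=c_j\check u_j$. The constant $c_j$ is non-zero and depends only on the $W$-orbit of $\alpha_j$. At a nodal point of $\widetilde A$ consider the assignment
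\begin{equation}\label{Phi}
\gamma_{(s,\kappa)}\longmapsto\Big(\prod_{j\in I(s,\kappa)}c_j\Big)\,\check\gamma_{(\kappa,s)} .
\end{equation}
The factor in Proposition \ref{nodal}(iii) is the same for both groups. So \eqref{Phi} does not depend on the orientations.

Let $Z\subset B$ be critical. Its general point is nodal by Proposition \ref{delta}. By Lemma \ref{flat}, formula \eqref{Phi} defines an isomorphism $\varphi$ between the untwisted local systems $\Lc_Z$ and $\check\Lc_Z$ over $\widetilde A$. In (P) this is already an isomorphism over a dense open subset of $Z$. In (A) it is $W$-equivariant, because the base sections come from $A$, and we use
\[
\check\psi_{\mu,\lambda}^{-1}\circ\varphi\circ\psi_{\lambda,\mu}.
\]
By Construction \ref{psi}, a change of the lifts multiplies $\psi_{\lambda,\mu}$ on the summand $(s,\kappa)$ and $\check\psi_{\mu,\lambda}$ on the summand $(\kappa,s)$ by the same scalar. So the composition does not depend on the lifts. As $W$ permutes the lifts, the composition is $W$-equivariant, and it descends to an isomorphism $\Lc_Z\cong\check\Lc_Z$.

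Tensor this isomorphism with $\bigwedge^\bullet(\Tb^{\ab})^\vee$ and take intermediate extensions. By Corollary \ref{supp}, the sum over $Z$ is an isomorphism of graded perverse sheaves $\Phi\colon Q\to\check Q$. It commutes with the $\iota_v$ and maps $Q_{(s,\kappa)}$ to $\check Q_{(\kappa,s)}$, since both properties can be checked at the general points of the supports. So it is an isomorphism of $\Lambda$-modules. It preserves the unit $\gamma_{(1,1)}$.

By Lemma \ref{flat}(i) and (ii), $\Phi$ is given by \eqref{Phi} on every class $\gamma_\xi$ at every nodal point. Let $a$ be a general point of a critical stratum. The map $\overline R_a\to\overline{\check R}_a$ induced by $\Phi$ is $\Ss$-linear. By Lemma \ref{flat}(iii) and Proposition \ref{nodal}(i), it is therefore the restriction of the map
\[
u_j\mapsto c_j\check u_j,\qquad\varepsilon_s\chi_\kappa\mapsto\check\chi_s\check\varepsilon_\kappa .
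\]
This is an isomorphism of group algebras. By Proposition \ref{crit}(ii), $\Phi$ is multiplicative.
\end{proof}

\section{Splitting the perverse filtration}\label{split}

We now work in situation (P) and show that the Chen--Ruan ring is isomorphic to its associated graded. For ordinary cohomology, statements of this kind are known to follow from $P=W$; see \cite{Su} for reductive groups, and \cite{BMSY,MD} for the question for general Lagrangian fibrations. We need the twisted sectors and their product, and we give a direct argument.

Let $B_0\subset B$ be the fibre over $0\in\tf^S$. It is a vector space of dimension $d$ on which $\Gm$ acts with positive weights. Since $IM\to\tf^S$ is smooth, $K$ is locally acyclic over $\tf^S$, and restriction to $B_0$ respects its perverse truncations up to shift. The cohomology of $K$ on both $B$ and $B_0$ is its stalk at $0$. Therefore
\begin{equation}\label{restr}
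H^*_{\CR}(M_0)=H^*(B,K)
\end{equation}
as filtered rings. The filtration $P_\bullet$ is multiplicative by Corollary \ref{mult}.

\subsection{Operators on Hodge cohomology}

Let $N$ run through the components of $IM_0$, and put
\[
\Ac^{p,q}=\bigoplus_NH^{q-m_N}(N,\Omega_N^{p-m_N}).
\]
The Chen--Ruan formula defines a product on $\Ac$. The group $\Gm$ acts on $\Ac$ with finite-dimensional weight spaces $\Ac_w$.

\begin{lemma}\label{weights}
We have $\Ac_w=0$ for $w<0$, and $\Ac_0=H^*_{\CR}(M_0)$ as rings.
\end{lemma}

\begin{proof}
The stack $\overline N=[(N\times\mathbb A^1\setminus\pi^{-1}(0)\times0)/\Gm]$ is a smooth compactification of $N$ with smooth boundary divisor $\partial$. The group $\Gm$ acts trivially on $\partial$ and on $\Omega^p(\log\partial)|_\partial$, and with weight one on the normal bundle. Filter $\Omega_N^p$ by pole order. The first step contributes $H^q(\overline N,\Omega^p(\log\partial))=\gr_F^pH^{p+q}(N)$, which has weight zero. The quotient of order $w\geq1$ has weight $w$. So $\Ac_0=\gr_FH^*_{\CR}(M_0)$, and there are no negative weights.

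The cohomology of $N$ is pure, because $N$ is smooth and has the same cohomology as its proper fibre over $0$. The Chen--Ruan product is a morphism of Hodge structures, after a Tate twist by the ages. So the Hodge decomposition identifies the ring with $\Ac_0$.
\end{proof}

Wedge product with $\sigma$ and contraction $\sigma^-$ with the Poisson bivector define an action of $\mathfrak{sl}_2$ on $\Ac$, with $[\sigma,\sigma^-]=p-d$. Let $\eta\in H^1(M_0,\Omega^1)$ be the class of an equivariant ample line bundle, and put $\es=[\sigma^-,\eta]$. Up to sign, $\es$ is contraction with the class in $H^1(N,T_N)$ which corresponds to $\eta$ under $\sigma$. It has weight $-1$, so it kills $\Ac_0$.

\begin{lemma}\label{der}
The operator $\es$ is a derivation of the Chen--Ruan product, and it commutes with $\eta$.
\end{lemma}

\begin{proof}
It is a derivation of the cup product on each component of $IM_0$ and of $I^2M_0$. It kills $\eta$ and $c_{\mathrm{top}}(\mathrm{Ob})$, since these have weight zero and the proof of Lemma \ref{weights} also applies to $I^2M_0$. It remains to see that it commutes with $p_k^*$ and $p_{3*}$.

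An automorphism group in $M_0$ is a finite subgroup of the Borel subgroup at $\infty$, so it is abelian. Thus on a component $N'$ of $I^2M_0$ the automorphisms $s,t$ are central. They act without invariants on the normal bundle of $p_k\colon N'\to N$, so this bundle has no cohomology. Hence the class in $H^1(N,T_N)$ pulls back to the image of the class in $H^1(N',T_{N'})$, and $\es$ commutes with $p_k^*$.

The same holds for cohomology with supports in $\pi^{-1}(0)$, which is the graded Serre dual of Hodge cohomology. By the Leibniz rule, $\es$ is skew-adjoint for this duality, since there are no forms of degree $\dim N+1$. So $\es$ commutes with the transpose $p_{3*}$ of $p_3^*$.
\end{proof}

We also have $[\sigma,\eta]=[\sigma^-,\es]=0$ and $[\sigma,\es]=\eta$. So the Lie algebra $\mathfrak p=\mathfrak{sl}_2\ltimes\mathfrak n$, with $\mathfrak n=\langle\eta,\es\rangle$ abelian, acts on $\Ac$. It preserves $2w-p+q$, so $\Ac$ is a sum of finite-dimensional representations.

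\begin{lemma}\label{filt}
The perverse filtration of $\Ac_0$ extends to a filtration $P_\bullet$ of $\Ac$, compatible with the gradings, with the following properties.
\begin{enumerate}
\item The operators $\sigma,\sigma^-,\eta,\es$ raise it by at most $1,-1,2,1$ respectively.
\item The map $\eta^k\colon\gr^P_{d-k}\Ac\to\gr^P_{d+k}\Ac$ is bijective for all $k\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $N$, and let $z_1,\dots,z_d$ be homogeneous coordinates on $B_0$. Let $\mathcal C$ be the \v Cech complex of $\bigoplus_p\Omega_N^p[-p]$ for a $\Gm$-stable affine cover of the coarse space. Put
\[
\Gc=\mathcal C[\zeta_1,\dots,\zeta_d],\qquad\text{with differential }d_{\mathcal C}+\sum_k\zeta_k\,dz_k\wedge,
\]
where the $\zeta_k$ have degree zero. This complex computes the associated graded of the filtered $\mathcal D$-module direct image of $\omega_N$ \cite{Lau}. Adjoin odd variables $\epsilon_k$ with $d\epsilon_k=\zeta_k$. The resulting complex $\Gc[\epsilon]$ is the associated graded of the de Rham complex of the direct image, and setting $\zeta=\epsilon=0$ gives a quasi-isomorphism $\Gc[\epsilon]\to\mathcal C$.

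Saito's theorems \cite{Sa} apply through the coarse space of $N$, which has quotient singularities. They say that the filtered direct image is strict, is the sum of its shifted cohomology modules, and satisfies relative hard Lefschetz. We define $P_\bullet$ by the subcomplexes $(\tau_{\leq n}\Gc)[\epsilon]$, numbered so that the Lefschetz symmetry is centred at $d$. This gives (ii) and the claim for $\eta$. In weight zero the filtered de Rham complex is strict by Lemma \ref{weights}, and so are its truncations, being direct summands. Hence on $\Ac_0$ we recover the perverse filtration.

The form $\sigma$ is exact, so it acts by zero on the cohomology modules of the direct image. By strictness it acts by zero on the cohomology of $\Gc$. So it maps $\tau_{\leq n}\Gc$ into $\Gc^{\leq n+1}+d\Gc^{n+1}$, a subcomplex quasi-isomorphic to $\tau_{\leq n+1}\Gc$. This proves the claim for $\sigma$.

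The commutator $i_k=[\sigma^-,dz_k\wedge]$ is contraction with the Hamiltonian vector field of $z_k$. The $z_k$ Poisson commute on $N$, so $i_k$ anticommutes with the differential of $\Gc$. Hence
\[
\sigma^-+\sum_k\epsilon_ki_k
\]
commutes with the differential of $\Gc[\epsilon]$, and it lifts $\sigma^-$. Now $\sigma^-$ lowers the degree in $\Gc$ by two, while $i_k$ lowers it by one and preserves cocycles. So this lift maps $(\tau_{\leq n}\Gc)[\epsilon]$ into $(\tau_{\leq n-1}\Gc)[\epsilon]$. This proves the claim for $\sigma^-$, and the claim for $\es=[\sigma^-,\eta]$ follows.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

\begin{proposition}\label{splitting}
There is an isomorphism of filtered rings $H^*_{\CR}(M_0)\cong\gr^PH^*_{\CR}(M_0)$ which preserves Hodge types.
\end{proposition}

\begin{proof}
By Lemma \ref{filt}, $\mathfrak p$ acts on $\gr^P\Ac$. Let $i$ denote the perversity and put $j=i-p$. We first extend this action to $\mathfrak{sl}_3$, as Schnell does for manifolds \cite{Sch}. The Weyl element of $\mathfrak{sl}_2$ conjugates $\eta$ to $\pm\es$ and the grading $i-d$ to $j$. So by Lemma \ref{filt}(ii) there is an $\mathfrak{sl}_2$-triple $(\es,j,\mathsf f)$. The operator $\sigma$ has $j$-weight $-1$ and is killed by $(\ad\es)^2$, hence $[\mathsf f,\sigma]=0$. Together with $[\sigma^-,\es]=0$ and $[p,\es]=-\es$, this gives the Chevalley relations of type $A_2$. They imply the Serre relations in a finite-dimensional representation. Thus $\mathfrak{sl}_3$ acts, and $\mathfrak n$ is the nilradical of a maximal parabolic subalgebra.

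Next we show that $\Ac\cong\gr^P\Ac$ as filtered graded $\mathfrak p$-modules. Choose a graded $\mathfrak{sl}_2$-equivariant splitting of the filtration by $2i-p$. The action of $\mathfrak n$ on $\Ac$ then differs from the graded action by terms of lower order. The leading term is an $\mathfrak{sl}_2$-invariant $1$-cocycle of $\mathfrak n$ with values in $\mathrm{End}(\gr^P\Ac)$. For the irreducible $\mathfrak{sl}_3$-module of highest weight $(n_1,n_2)$, Kostant's theorem \cite{Ko} says that $H^1(\mathfrak n,-)$ is the irreducible $\mathfrak{sl}_2$-module of highest weight $n_1+n_2+1$. This has no invariants. So the leading term is a coboundary, and we can remove it by changing the splitting. On each finite-dimensional summand this process stops after finitely many steps.

The space $\gr^P\Ac_0$ is killed by $\es$, so it consists of highest weight vectors for $(\es,j,\mathsf f)$. Its intersection with the image of $\es^k$ is therefore its part with $j\geq k$. By the previous paragraph, the subspaces
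\[
H^{p,q}_k=\Ac_0^{p,q}\cap P_{p+k}\cap\im\es^k\qquad(k\geq0)
\]
split the perverse filtration of $\Ac_0$.

This splitting is multiplicative. Indeed, let $x=\es^kx'$ and $y=\es^ly'$ lie in $\Ac_0$. Then $\es x=\es y=0$, so Lemma \ref{der} gives
\[
\es^{k+l}(x'y')=\binom{k+l}{k}xy .
\]
Since $P_\bullet$ is multiplicative on $\Ac_0$, we get $H_k^{p,q}\cdot H_l^{p',q'}\subset H_{k+l}^{p+p',q+q'}$.
\end{proof}

\begin{theorem}\label{global}
In situation \textup{(P)} there is an isomorphism of graded algebras $H^*_{\CR}(M_0)\cong H^*_{\CR}(\check M_0)$ which preserves the Hodge decomposition and the perverse filtration.
\end{theorem}

\begin{proof}
Proposition \ref{splitting}, equation \eqref{restr} and Theorem \ref{main} give ring isomorphisms
\[
H^*_{\CR}(M_0)\cong H^*(B,Q)\xrightarrow{\ \Phi\ }H^*(B,\check Q)\cong H^*_{\CR}(\check M_0).
\]
It remains to see that $\Phi$ preserves Hodge types. The isomorphism of Corollary \ref{supp} is defined by cap products, so it is one of rational variations of Hodge structure. Its part of top degree is a summand of $\mathcal H^{2d}(K)$, which has type $(d,d)$ by Lemma \ref{age}. So $\Lc_Z$ and $\check\Lc_Z$ both have type $(\codim Z,\codim Z)$. Any complex morphism between them is a linear combination of rational ones. Hence $\Phi$ is a complex linear combination of morphisms of Hodge modules.
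\end{proof}

For $g\geq2$, the difference map $X\times X\to\mathrm{Pic}^0(X)$ is quasi-finite away from the diagonal. So only countably many points $\infty$ violate the condition on a single puncture in (P). This completes the proof of Theorem \ref{A}.

\end{document}
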